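\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\Ac}{\mathring{A}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dmu}{\,d\mu}
\newcommand{\rmin}{r_{\min}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\CB}{\mathcal{B}}

\title{Uniqueness and maximality of foliations\\ by surfaces of Willmore type under optimal decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
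\maketitle

\begin{abstract}
We construct the foliation by area-constrained Willmore spheres in ends which differ from Schwarzschild by a small multiple of $m/r$, and show by a scalar flat example that smallness is necessary. Outside a fixed compact set, the leaves are the only enclosing critical points with non-negative Hawking mass, and they maximize the Hawking mass among all closed surfaces of the same area. Our results settle two conjectures of Eichmair, Koerber, Metzger and Schulze.
\end{abstract}

\section*{Introduction}

A closed surface $\Sigma$ in a Riemannian three-manifold $(M,g)$ is of \emph{Willmore type} if, for some $\lambda\in\IR$,
\begin{equation}\label{eq:W}
  \Delta H+H|\Ac|^2+H\,\Rc(\nu,\nu)+\lambda H=0 .
\end{equation}
We write $\gamma$ for the induced metric, $\nu$ for the outer normal, $A$ for the second fundamental form, and $H$ and $\Ac$ for its trace and trace free part. The Ricci and scalar curvature of $g$ are $\Rc$ and $\Sc$. Surfaces are smooth, closed and embedded unless stated otherwise.

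Define the area radius $R$ by $|\Sigma|=4\pi R^2$. Solutions of \eqref{eq:W} are the critical points, for fixed area, of the Hawking mass
\[
  m_H(\Sigma)=\frac{R}{32\pi}\Big(16\pi-\int_\Sigma H^2\dmu\Big).
\]
The basic examples are the centered spheres in the Schwarzschild metric $g^S_m=(1+\frac m{2r})^4g^e$. Here $m>0$, $r=|x|$, and $g^e$ is the Euclidean metric. For a surface in an asymptotically flat end we put $\rmin=\min_\Sigma r$.

The analogous theory for constant mean curvature is well developed. Huisken and Yau \cite{HY} constructed a foliation near infinity, Qing and Tian \cite{QT} proved its uniqueness with no relation between $\rmin$ and $R$, and Chodosh and Eichmair \cite{CE} obtained global uniqueness.

For equation \eqref{eq:W} a foliation was first found by Lamm, Metzger and Schulze \cite{LMS}, assuming $|g-g^S_m|\le\eta r^{-2}$ and $|\Sc|\le\eta r^{-5}$ with $\eta$ small. They proved uniqueness among nearly centered spheres with $H>0$ and $\lambda>0$. Koerber \cite{Ko} showed that the leaves maximize $m_H$ among nearly centered spheres. Eichmair and Koerber \cite{EK1,EK2} treated all metrics with $g-g^S_m=O(r^{-2})$, identified the necessary conditions on $\Sc$, and proved uniqueness in the range $\rmin\ge\delta R$. A spacetime version is given in \cite{PD}. Eichmair, Koerber, Metzger and Schulze \cite{EKMS} extended uniqueness to the range $\log R\ll\rmin$. They conjectured that this last restriction can be removed, and that the leaves maximize $m_H$ among all spheres of the same area with $\rmin$ large. As they point out, both statements were open even for $g=g^S_m$.

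We prove both conjectures, and at the same time weaken the decay of $g-g^S_m$ by a full power of $r$. Call $(M,g)$ \emph{$(m,\eta,\Lambda)$-asymptotically Schwarzschild} if it has an end, identified with the complement of a ball in $\IR^3$, on which for large $r$
\begin{gather}
  \sum_{j=0}^4r^{1+j}|\partial^j(g-g^S_m)|\le\eta m,\tag{A}\label{A}\\
  \sum_{j=0}^2r^{4+j}|\partial^j\Sc|\le\Lambda m^2,\qquad r^4\,\Sc\ge-\eta m^2.\tag{B}\label{B}
\end{gather}
We also use the following versions of the conditions in \cite{EK1}, again for large $r$:
\begin{gather}
  r^3\partial_r(r^2\Sc)\le\eta m^2,\tag{C}\label{C}\\
  r^4|\Sc(x)-\Sc(-x)|\le\eta m^2.\tag{D}\label{D}
\end{gather}
For scalar flat ends only \eqref{A} is a restriction. The hypotheses of the foliation theorem in \cite{EK1} imply \eqref{A}--\eqref{D} for some $\Lambda$ and every $\eta>0$. Like \cite{EK1}, we use one more derivative of $g$ than \cite{LMS}.

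For every $\Lambda>0$ there are constants $\eta_0,\delta>0$ such that the next three theorems hold whenever $(M,g)$ is $(m,\eta,\Lambda)$-asymptotically Schwarzschild with $\eta\le\eta_0$.

\begin{mainthm}\label{thm:ex}
Assume \eqref{C}. There is a smooth family $\{\Sigma_R\}_{R\ge R_0}$ of spheres of Willmore type which enclose the origin and satisfy
\[
  |\Sigma_R|=4\pi R^2,\qquad \rmin\ge\delta R,\qquad H>0,\qquad m_H\ge m/2,\qquad m\le R^3\lambda\le3m .
\]
The parameter $\lambda$ is strictly decreasing in $R$. If also \eqref{D} holds, these spheres foliate a neighborhood of infinity.
\end{mainthm}

\begin{mainthm}\label{thm:un}
For every $\varepsilon>0$ there is $r_0$ with the following property. Let $\Sigma\subset\{r>r_0\}$ be of Willmore type. Suppose that $m_H(\Sigma)\ge0$, or that $\Sigma$ is a sphere with $\int H^2\dmu\le32\pi-\varepsilon$. Then $\rmin\ge\delta R$. If moreover \eqref{C} holds and $\Sigma$ encloses the origin, then $\Sigma=\Sigma_R$.
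\end{mainthm}

\begin{mainthm}\label{thm:max}
Assume \eqref{C}. There is $r_0$ such that every surface $\Sigma\subset\{r>r_0\}$, of any topology, with area radius $R\ge R_0$ satisfies
\[
  m_H(\Sigma)\le m_H(\Sigma_R).
\]
Equality holds only if $\Sigma=\Sigma_R$.
\end{mainthm}

Theorem~\ref{thm:max} contains the second conjecture of \cite{EKMS}. The first one is part (i) of the following corollary.

\begin{maincor}\label{cor}
{\rm(i)} Suppose that $\partial^j(g-g^S_m)=O(r^{-2-j})$ for $j\le4$ and that $\partial_r(r^2\Sc)\le0$ near infinity. Then every surface of Willmore type with $m_H\ge0$ and with $R$ and $\rmin$ sufficiently large is one of the $\Sigma_R$.

{\rm(ii)} There is a universal constant $C$ such that every surface in $(\{r\ge Cm\},g^S_m)$ has $m_H\le m$, with equality only for centered spheres.
\end{maincor}

The exponent in \eqref{A} cannot be lowered, and $\eta$ cannot be taken large.

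\begin{mainthm}\label{thm:sharp}
There is a scalar flat metric of ADM mass $1$ on the complement of a ball, with $\partial^j(g-g^S_1)=O(r^{-1-j})$ for all $j$, such that no neighborhood of infinity is foliated by spheres of Willmore type with $\sup\int H^2\dmu<32\pi$.
\end{mainthm}

Known examples show that Theorem~\ref{thm:un} fails without the lower bound on $\Sc$ \cite{EK2}, and that under \eqref{A}--\eqref{D} there may be large solutions far from the origin which do not enclose it \cite{EK1}. Theorem~\ref{thm:max} fails for surfaces near the Schwarzschild horizon \cite{Ko}. We do not know whether the constant $32\pi$ is optimal.

The proofs rest on one observation. In \cite{LMS}, equation \eqref{eq:W} is divided by $H$ and integrated to show that $m_H\ge0$. Before integration, the same identity says that the metric $H^2\gamma$ has constant curvature up to terms which are \emph{quadratic} in $g-g^e$. The Kazdan--Warner obstruction for this metric is therefore a balancing condition from which all first order terms have disappeared.

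The paper is organized as follows. In section~\ref{sec:pre} we replace the interior of $M$ by an almost flat ball. Section~\ref{sec:int} contains integral estimates. Section~\ref{sec:imp} proves pointwise estimates, uniform in $R/\rmin$, which give $H>0$. In section~\ref{sec:pos} we show that if $\rmin\ll R$, then $H^2\gamma$ would resemble a round sphere with a single cone point, which is impossible. Section~\ref{sec:red} treats the range $\rmin\sim R$. Theorems~\ref{thm:ex}--\ref{thm:max} are proved in section~\ref{sec:fol}, and Theorem~\ref{thm:sharp} in section~\ref{sec:exa}.

\section{Preliminaries}\label{sec:pre}

\subsection{Geometric equations}

With $K$ the Gauss curvature of $\gamma$, the Gauss and Codazzi equations read
\begin{equation}\label{eq:GC}
  2K=\Sc-2\Rc(\nu,\nu)+\tfrac12H^2-|\Ac|^2,\qquad \dv\Ac=\tfrac12\nabla H+\Rc(\nu,\cdot)^T .
\end{equation}
For a sphere, the Gauss--Bonnet theorem gives
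\begin{equation}\label{eq:mH}
  m_H=\frac R{16\pi}\int_\Sigma\Sc-2\Rc(\nu,\nu)-|\Ac|^2\dmu .
\end{equation}
If $H>0$ and $\lambda\in\IR$, we set
\[
  E=H^{-1}\Delta H+|\Ac|^2+\Rc(\nu,\nu)+\lambda,\qquad q=|\nabla\log H|^2+\tfrac12|\Ac|^2+\tfrac12\Sc .
\]
Thus \eqref{eq:W} means $E=0$. For a constant $c>0$ let $\hat\gamma=cH^2\gamma$. By \eqref{eq:GC}, its Gauss curvature and area element satisfy
\begin{equation}\label{eq:hat}
  \hat K\,d\hat\mu=(K-\Delta\log H)\dmu=\big(\tfrac14H^2+\lambda+q-E\big)\dmu .
\end{equation}
Euclidean quantities carry the superscript $e$. The position vector on the unit sphere $S^2$ is $y$, and $S_1(\xi)=\xi+S^2$.

\subsection{Filling in the end}

Let $w=\max(r,1)$. We shall work with metrics on all of $\IR^3$ such that
\begin{equation}\label{eq:flat}
  \sum_{j=0}^4w^{1+j}|\partial^j(g-g^e)|\le C_0m ,
\end{equation}
where $m$ is small. Conditions \eqref{A}--\eqref{D} are scale invariant. By choosing a large unit of length, we may assume that they hold for $r\ge\frac14$ and that $m$ is as small as we like.

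\begin{lemma}\label{lem:fill}
If $m$ and $\eta$ are smaller than a universal constant, then $g|_{\{r\ge1\}}$ extends to a metric on $\IR^3$ which satisfies \eqref{eq:flat} and $\Sc\ge-C_0\eta m^2w^{-4}$, with $C_0$ universal.
\end{lemma}

We call such an extension a \emph{filled metric}.

\begin{proof}
Choose a smooth radial function $V$ with $V=1/r$ for $r\ge1$ and $\Delta^eV<0$ for $r<1$. Let $\chi$ be a cutoff function with $\chi=0$ for $r\le\frac14$ and $\chi=1$ for $r\ge\frac12$. Put
\[
  \phi=1+\frac m{2r},\qquad\psi=\phi^{-1}\Big(1+\frac m2V\Big),\qquad\tilde g=\psi^4\big(g^S_m+\chi(g-g^S_m)\big).
\]
This metric is smooth on $\IR^3$, equals $g$ for $r\ge1$, and satisfies \eqref{eq:flat}. For $r\le\frac12$ its scalar curvature is $-4m\Delta^eV+O(\eta m+m^2)>0$. For $\frac12\le r\le1$ it is $\psi^{-5}(\psi\,\Sc-8\Delta_g\psi)$. There $\Delta_{g^S_m}\psi=\frac m2\phi^{-5}\Delta^eV\le0$, and $|\Delta_g\psi-\Delta_{g^S_m}\psi|\le C\eta m^2$ since $\psi-1=O(m)$ in $C^2$.
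\end{proof}

\subsection{Willmore surfaces in Euclidean space}

Let $\Gamma$ be a closed immersed surface in $\IR^N$, and let $W=\int|\vec H|^2$. Then $W\ge16\pi$, with equality only for round spheres. By \cite{Si},
\begin{equation}\label{eq:simon}
  |\Gamma\cap B_s(x)|\le CWs^2,\qquad\text{and}\qquad(\diam\Gamma)^2\le CW|\Gamma|\quad\text{if $\Gamma$ is connected}.
\end{equation}
The Li--Yau inequality \cite{LY} bounds the density at each point by $W/16\pi$. It also holds for compactly supported integral varifolds \cite[Appendix A]{KS}.

A Willmore surface is a solution of \eqref{eq:W} in $(\IR^3,g^e)$ with $\lambda=0$. By Bryant \cite{Br}, Willmore spheres have $W\in16\pi\mathbb N$. We also need the following result of Kuwert and Sch\"atzle \cite[Sections 3 and 4]{KS}; see also \cite{BR}. Let a compact Willmore surface with $\int|A|^2<\infty$ be smooth except at finitely many points $p_j$ of density less than $2$. Then it is an embedded $C^{1,\alpha}$ disc near each $p_j$. There are residues $c_j\in\IR^3$ such that the first variation of $W$ along a smooth vector field $X$ is $\sum_j\langle c_j,X(p_j)\rangle$, and the surface is smooth at $p_j$ if $c_j=0$.

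\begin{lemma}\label{lem:class}
Let $\Gamma_i\subset\IR^3$ be spheres with $\limsup W(\Gamma_i)<32\pi$. Suppose that they converge in $C^3_{\rm loc}(\IR^3\setminus\{0\})$, possibly with several sheets, to a non-empty properly immersed Willmore surface. Then the closure of the limit is a plane or a round sphere, and the multiplicity is one.
\end{lemma}

\begin{proof}
Invert at a point which lies neither on the limit nor at the origin. This preserves $W(\Gamma_i)$. The new surfaces are uniformly bounded and converge away from two points $p_1,p_2$. By \eqref{eq:simon} no area concentrates there. The limit $\Gamma$ is thus a compactly supported integral varifold with $W<32\pi$, and $\int|A|^2<\infty$ by Gauss--Bonnet and lower semicontinuity. Its density is less than $2$ everywhere, so it is embedded with multiplicity one.

Similarities preserve $W$, and an infinitesimal similarity can take arbitrary values at two given points. Hence both residues vanish and $\Gamma$ is smooth. It is connected since $W<32\pi$. It has genus zero, since it embeds in $\Gamma_i$ after removal of two discs. By Bryant's theorem it is round.
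\end{proof}

\section{Integral curvature estimates}\label{sec:int}

In this section $g$ satisfies \eqref{eq:flat}, $m$ is small in terms of $C_0$, and $C$ depends only on $C_0$ and on the exponent $\alpha$ below. For a surface $\Sigma$ we write $\rho=\min_\Sigma w$. Condition \eqref{eq:flat} gives
\begin{equation}\label{eq:AAe}
  |A-A^e|+|H-H^e|\le Cm\big(w^{-1}|A^e|+w^{-2}\big),\qquad|\Rc|\le Cmw^{-3}.
\end{equation}

\begin{lemma}\label{lem:int}
Let $\Sigma$ be an immersed sphere with $\int H^2\dmu\le32\pi$. Then $\int|A|^2\dmu\le C$, $\diam\Sigma\le CR$, and
\begin{gather}
  \int_{\{w\ge s\}}w^{-\alpha}\dmu\le Cs^{2-\alpha}\quad(\alpha>2),\qquad\int_{\{w\le s\}}w^{-\alpha}\dmu\le Cs^{2-\alpha}\quad(0\le\alpha<2),\label{eq:wt}\\
  \Big|\int H^2\dmu-\int(H^e)^2\dmu^e\Big|\le\frac{Cm}\rho,\qquad m_H\le\frac{CmR}\rho.\label{eq:cmp}
\end{gather}
If $\Sigma$ is of Willmore type, then $R^2|\lambda|\le Cm/\rho$.
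\end{lemma}

\begin{proof}
Let $W=\int(H^e)^2\dmu^e$, so that $\int|A^e|^2\dmu^e=W-8\pi$. Summing \eqref{eq:simon} over dyadic annuli gives \eqref{eq:wt} with an extra factor $W$. Hence \eqref{eq:AAe} yields $\big|\|H\|_{L^2}-W^{1/2}\big|\le Cm\rho^{-1}W^{1/2}$. So $W\le C$, and all claims but the last follow, using $W\ge16\pi$ for the bound on $m_H$.

For the last claim we vary by dilations, as is done for small surfaces in \cite{LM}. The surface $e^t\Sigma$ in the metric $g$ corresponds to $\Sigma$ in the metric $e^{2t}g_{ab}(e^tx)$. The factor $e^{2t}$ does not affect $\int H^2\dmu$. With $k_{ab}=x\cdot\partial g_{ab}$ we obtain, at $t=0$,
\[
  \Big|\frac d{dt}\int H^2\dmu\Big|\le C\int|k||A|^2+|\nabla k||A|\dmu\le\frac{Cm}\rho,\qquad\frac d{dt}|e^t\Sigma|=(2+O(m))|\Sigma| .
\]
By \eqref{eq:W} the first derivative is $2\lambda$ times the second.
\end{proof}

For high genus the term $|A^e|$ in \eqref{eq:AAe} is not under control. We avoid it by passing to higher codimension.

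\begin{lemma}\label{lem:genus}
Every surface in $(\IR^3,g)$ with $\int H^2\dmu\le16\pi$ is a sphere.
\end{lemma}

\begin{proof}
For a suitable constant $C_1$ we have
\[
  g':=\big(1+C_1m(1+r^2)^{-1/2}\big)g=g^e+mk,\qquad k\ge w^{-1}g^e,\qquad|\partial^jk|\le Cw^{-1-j}\quad(j\le4).
\]
We realize $k$ by a map into Euclidean space, using Nash's reduction to compact manifolds \cite{Na}. Choose balls $B_{s_j}(x_j)$ with $s_j=w(x_j)/10$ whose halves cover $\IR^3$ and whose doubles fall into a bounded number of disjoint families. Let $\chi_j$ be a subordinate partition of unity with the natural derivative bounds. Fix a smooth map $F:\IR^3\to S^3$ which is constant outside $B_2(0)$ and maps this ball diffeomorphically onto the complement of a point. Put $F_j(x)=F((x-x_j)/s_j)$. For small $c>0$ the tensor $k'=k-c\sum s_jF_j^*g_{S^3}$ is positive, and
\[
  k=\sum_js_jF_j^*h_j,\qquad h_j=c\,g_{S^3}+s_j^{-1}(F_j)_*(\chi_jk').
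\]

The metrics $h_j$ are uniformly positive and bounded in $C^4$. They therefore have smooth isometric embeddings $\iota_j$ into a fixed Euclidean space which are uniformly bounded in $C^2$. Indeed, subtract the metric induced by a small free embedding. By precompactness the remainder is $C^3$-close to one of finitely many smooth metrics. These are embedded by Nash's theorem, and the error is absorbed by perturbing the free embedding \cite{Gu}.

Translate $\iota_j$ so that $\iota_j\circ F_j$ has compact support. Add up the maps $s_j^{1/2}\iota_j\circ F_j$, with orthogonal targets for different families. The sum $J$ induces $k$ and satisfies $|\partial^2J|\le Cw^{-3/2}$. So $x\mapsto(x,\sqrt m\,J(x))$ embeds $(\IR^3,g')$ isometrically in a fixed $\IR^N$, with second fundamental form at most $C\sqrt m\,w^{-3/2}$. The conformal change from $g$ to $g'$ alters $\|H\|_{L^2}$ by at most $Cm\|w^{-2}\|_{L^2}$. Using \eqref{eq:simon} in $\IR^N$, we find for the image of $\Sigma$
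\[
  \|\vec H\|_{L^2}\le\sqrt{16\pi}+C\sqrt m\,\|w^{-3/2}\|_{L^2}\le\sqrt{16\pi}+C\sqrt m\,\|\vec H\|_{L^2}.
\]
Hence $W\le16\pi+C\sqrt m$, and $\Sigma$ is connected. The infimum of $W$ over orientable surfaces of a given positive genus in $\IR^N$ is attained \cite{Si,BK}, so it exceeds $16\pi$. It tends to $32\pi$ as the genus tends to infinity \cite{KLS}. For small $m$ the genus must therefore be zero.
\end{proof}

\section{Improved curvature estimates}\label{sec:imp}

\begin{definition}
A sequence $(g_i,\Sigma_i)$ is \emph{admissible} if $g_i$ satisfies \eqref{eq:flat} with $C_0$ fixed and $m_i\to0$, and $\Sigma_i$ is a sphere of Willmore type in $(\IR^3,g_i)$ with
\[
  \limsup\int H^2\dmu<32\pi,\qquad R_i\to\infty,\qquad\sup\rho_i/R_i<\infty .
\]
\end{definition}

We usually omit the index $i$, take it large, and pass to subsequences freely. Constants may depend on the sequence but not on $i$. By Lemma~\ref{lem:int} we have $w\le CR$ on $\Sigma$, and $R^2\lambda\to0$.

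\begin{remark}\label{rem:adm}
Consider a fixed end with $\partial^j(g-g^e)=O(r^{-1-j})$ for $j\le4$. Spheres of Willmore type in it with $\limsup\int H^2\dmu<32\pi$, $\rmin\to\infty$ and $\rmin\le CR$ give an admissible sequence. To see this, take $\rmin^{1/2}$ as the unit of length and cut off $g-g^e$ inside the unit ball.
\end{remark}

\begin{lemma}\label{lem:blow}
Along an admissible sequence, $w|A|\le C$ and $\sup w|\Ac|\to0$. Moreover, the following hold subsequentially, with multiplicity one.
\begin{enumerate}
\item[\rm(i)] $R^{-1}\Sigma$ converges to some $S_1(\xi)$ in $C^3_{\rm loc}(\IR^3\setminus\{0\})$.
\item[\rm(ii)] If $x_i\in\Sigma_i$ and $s=w(x_i)=o(R)$, then $s^{-1}\Sigma$ converges to a plane in $C^3_{\rm loc}(\IR^3\setminus\{0\})$. If $s$ is bounded, it converges in $C^3_{\rm loc}(\IR^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, after some rescaling, the curvature is locally bounded in an open set, the metrics tend to $g^e$ in $C^4_{\rm loc}$ there, and $\lambda\to0$. By \eqref{eq:simon} the surfaces consist locally of boundedly many graphs with $C^{1,1}$ bounds. Equation \eqref{eq:W} bounds $H$ in $W^{2,p}$, and hence the graphs in $W^{4,p}$, for all $p<\infty$. A subsequence therefore converges in $C^3_{\rm loc}$ to a Willmore surface.

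Assume that $\max w|A^e|\to\infty$. Rescale about a maximum point $x_i$ so that $|A^e|=1$ there. Since $w$ is $1$-Lipschitz and $w\le CR$, the preceding paragraph applies on all of $\IR^3$. By \eqref{eq:cmp} and Lemma~\ref{lem:class} the limit is a round sphere. As $\Sigma$ is connected, all of it converges to this sphere, so $R|A^e(x_i)|$ is bounded. This contradicts $w\le CR$. With \eqref{eq:AAe} we get $w|A|\le C$.

Now Lemma~\ref{lem:class} applies to the rescalings in (i) and (ii). In (i) the limit is bounded, and it has area $4\pi$ by \eqref{eq:simon}. In (ii) it cannot be a sphere, since together with the sphere from (i) this would give $\liminf\int H^2\dmu\ge32\pi$. All limits are umbilic, so $\sup w|\Ac|\to0$.
\end{proof}

\begin{proposition}\label{prop:curv}
Let $\bar H$ be the mean value of $H$. Along an admissible sequence,
\begin{equation}\label{eq:curv}
  \sup_\Sigma w^{1/2}\big(R|H-\bar H|+Rw|\nabla H|+w|\Ac|\big)+R^{5/2}|\lambda|\le Cm\rho^{-1/2}.
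\end{equation}
Moreover $RH\to2$ uniformly. In particular $H>0$ and $\int H^2\dmu\to16\pi$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:blow} and \eqref{eq:wt} we have $R\bar H\to2$, so it suffices to prove \eqref{eq:curv}. Let
\[
  f=R(H-\bar H),\qquad Q=\sup w^{1/2}\big(|f|+w|\Ac|\big)+R^{5/2}|\lambda| .
\]
Equations \eqref{eq:W} and \eqref{eq:GC} become
\begin{equation}\label{eq:f}
  \Delta f=-\big(|\Ac|^2+\Rc(\nu,\nu)+\lambda\big)(f+R\bar H),\qquad\dv\Ac=\frac1{2R}\nabla f+\Rc(\nu,\cdot)^T .
\end{equation}
Suppose that $m\rho^{-1/2}=o(Q)$ along a subsequence. Then $|\Rc|\le Cm\rho^{-1/2}w^{-5/2}=o(Q)w^{-5/2}$. Since $w|\Ac|\to0$, also $|\Ac|^2=o(Q)w^{-5/2}$. The first bracket in \eqref{eq:f} is $o(w^{-2})$, so its product with $f$ is $o(Q)w^{-5/2}$ as well.

On $s^{-1}\Sigma$ let $\tilde f=s^{1/2}f/Q$, and let $\tilde a$ be $s^{1/2}/Q$ times the trace free second fundamental form. Then $|\tilde f|\le(w/s)^{-1/2}$ and $|\tilde a|\le(w/s)^{-3/2}$, and
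\[
  \Delta\tilde f=-R\bar H\,\frac{s^{5/2}\lambda}Q+o(1)\Big(\frac ws\Big)^{-5/2},\qquad
  \dv\tilde a=\frac s{2R}\nabla\tilde f+o(1)\Big(\frac ws\Big)^{-5/2}.
\]
The divergence is elliptic on trace free symmetric tensors, and its kernel consists of the real parts of holomorphic quadratic differentials. By $L^p$ estimates, wherever the surfaces converge in Lemma~\ref{lem:blow}, we get $\tilde f\to f_\infty$ in $C^1_{\rm loc}$ and $\tilde a\to a_\infty$ in $C^0_{\rm loc}$. The limits satisfy $|f_\infty|\le r^{-1/2}$ and $|a_\infty|\le r^{-3/2}$.

\emph{The scale $s=R$.} Let $\ell=\lim R^{5/2}\lambda/Q$. By \eqref{eq:wt}, integrals of $\tilde f$ pass to the limit, so $\int f_\infty=0$. Since $\int\nu^e\dmu^e=\int H^e\nu^e\dmu^e=0$, we also have
\[
  \Big|\int f\nu^e\dmu^e\Big|\le R\int|H-H^e|\dmu^e\le CRm\rho^{-1/2}\int w^{-3/2}\dmu=o(Q)R^{3/2}.
\]
Thus $\int f_\infty\nu=0$. On $S_1(\xi)$ the distribution $\Delta f_\infty+2\ell$ is supported at the origin. By the bound on $f_\infty$ it is a multiple of the Dirac mass. Testing with $\nu$ shows that this multiple is zero. Hence $\ell=0$ and $f_\infty=0$. Now $a_\infty$ corresponds to a meromorphic quadratic differential on the sphere with at most one simple pole. Such a differential vanishes.

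\emph{Smaller scales.} By the previous step there are points $x_i$ with $s=w(x_i)=o(R)$ at which $|\tilde f|+|\tilde a|\ge\frac12$. Either $|x_i|=s$ or $s=1$. In both cases $x_i/s$ tends to a point near which the convergence in Lemma~\ref{lem:blow}(ii) holds. So $(f_\infty,a_\infty)\ne0$. On the limit plane, possibly punctured at the origin, $f_\infty$ is harmonic and $a_\infty$ is holomorphic. The bounds $|f_\infty|\le r^{-1/2}$ and $|a_\infty|\le r^{-3/2}$ force both to vanish, by Liouville's theorem or, in the punctured case, by Fourier and Laurent expansion. This is a contradiction.

Hence $Q\le Cm\rho^{-1/2}$. Then \eqref{eq:f} gives $|\Delta f|\le Cm\rho^{-1/2}w^{-5/2}$. Interior estimates on discs of radius comparable to $w$ yield the bound for $\nabla H$.
\end{proof}

\section{Position estimates}\label{sec:pos}

This section is devoted to the following theorem. The surfaces in it need not enclose the origin, and they may pass through the unit ball.

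\begin{theorem}\label{thm:pos}
Consider an admissible sequence such that
\begin{enumerate}
\item[\rm(a)] $\Sc\ge-o(1)m^2w^{-4}$ on $\Sigma$, and $\Sc\le Cm^2w^{-4}$ on $\Sigma\cap\{r\ge1\}$;
\item[\rm(b)] $\Rc=mr^{-3}(g^e-3\,dr^2+o(1))$ on $\{\theta\rho\le r\le2\theta\rho\}$, for some fixed $\theta\ge2$.
\end{enumerate}
Then $\liminf\rho/R>0$.
\end{theorem}

Both conditions hold for filled metrics with $\Lambda$ fixed and $m,\eta\to0$.

\subsection{Almost constant curvature on the sphere}

We need a form of the Kazdan--Warner obstruction \cite{KW} for perturbations that are small only in $L^1$.

\begin{lemma}\label{lem:KW}
Let $v_i$ and $\sigma_i$ be smooth functions on $S^2$ with $1-\Delta v_i=e^{2v_i}+\sigma_i$. Suppose that $\|\sigma_i\|_{L^1}\to0$, that $e^{2v_i}\to1$ weakly as measures, and that $\int ye^{2v_i}=0$. Then $|\int y\,\sigma_i|\le C\|\sigma_i\|_{L^1}^2$ for large $i$.
\end{lemma}

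\begin{proof}
The measures $\Delta v$ are bounded and tend weakly to zero. Hence $v-\bar v\to0$ in $L^4$, where $\bar v$ is the mean value. There is $s>0$ such that $|\Delta v|$ has mass at most $1$ on every disc of radius $s$, for large $i$. The Green function is bounded by $\frac1{2\pi}\log(C/\mathrm{dist})$. As in \cite{BM}, Jensen's inequality then gives $\int e^{4|v-\bar v|}\le C$. So $e^{2(v-\bar v)}\to1$ in $L^1$, and therefore $\bar v\to0$.

Put $N=e^{2v}-1-2v$. Then $|N|\le2v^2e^{2|v|}$, so $\|N\|_{L^1}\le C\|v\|_{L^4}^2$. We have
\[
  -(\Delta+2)v=N+\sigma,\qquad2\int yv=-\int yN .
\]
The kernel of $\Delta+2$ is spanned by the components of $y$. Thus $\|v\|_{L^4}\le C\|v\|_{L^4}^2+C\|\sigma\|_{L^1}$, and the quadratic term can be absorbed. Testing the equation with $y$ gives $\int y\sigma=-\int yN=O(\|\sigma\|_{L^1}^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pos}}

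Suppose that $\rho/R\to0$, and put $\kappa=m/\rho$. Since $\Sigma$ is connected, the sphere $S_1(\xi)$ of Lemma~\ref{lem:blow} passes through the origin, so $|\xi|=1$.

\emph{Step 1: a lower bound.} The surfaces $\rho^{-1}\Sigma$ converge to a plane at distance at most $1$ from the origin. On this plane $1-3\,dr(\nu)^2\ge\frac14$ where $r\ge2$. Let $\chi=\chi_0(r/\rho)$, where $\chi_0\ge0$ is a non-zero smooth function supported in $(\theta,2\theta)$. Multiply $E=0$ by $\chi$ and integrate. By (b), for some $c_0>0$,
\[
  c_0\kappa\le\int\chi\,\Rc(\nu,\nu)\dmu\le\int\langle\nabla\chi,\nabla\log H\rangle-\lambda\chi\dmu\le C\|\nabla\log H\|_{L^2}+C|\lambda|\rho^2 .
\]
By \eqref{eq:curv} the last term is $o(\kappa)$. Hence
\begin{equation}\label{eq:low}
  \int|\nabla\log H|^2\dmu\ge\kappa^2/C .
\end{equation}

\emph{Step 2: concentration.} Use \eqref{eq:hat} with $c=\frac14+\lambda\bar H^{-2}=\frac14+o(1)$. This gives
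\[
  \hat K\,d\hat\mu=d\hat\mu+\sigma,\qquad\sigma=\big(q+\lambda(1-H^2/\bar H^2)\big)\dmu .
\]
Let $D=\Sigma\cap\{w\le\sqrt{\rho R}\}$. From \eqref{eq:curv}, \eqref{eq:wt} and (a) we obtain
\[
  \int|\lambda|\,\Big|1-\frac{H^2}{\bar H^2}\Big|\dmu\le C\kappa^2\frac\rho R,\qquad
  \int_{\Sigma\setminus D}|q|\dmu\le C\kappa^2\Big(\frac\rho R\Big)^{1/2},\qquad
  \int\max(-\Sc,0)\dmu=o(\kappa^2).
\]
So, up to a measure of total variation $o(\kappa^2)$, the measure $\sigma$ is non-negative and supported in $D$. By \eqref{eq:low}, \eqref{eq:curv} and \eqref{eq:AAe}, its total variation satisfies $\kappa^2/C\le\|\sigma\|\le C\kappa$.

\emph{Step 3: uniformization.} Away from the origin, $R^{-1}\Sigma$ is a graph over $S_1(\xi)$, which we identify with $S^2$ by translation. Let $\Psi:(\Sigma,\gamma)\to S^2$ be the orientation preserving conformal diffeomorphism which, under this identification, fixes three given points other than $-\xi$. We obtain quasiconformal embeddings of domains exhausting $S^2\setminus\{-\xi\}$, with dilatation tending to $1$. By compactness of normalized quasiconformal maps \cite[Chapter II, \S5]{LV}, they converge locally uniformly to a conformal embedding. The limit extends to a M\"obius map with three fixed points, so it is the identity. As $\Psi$ is injective, the rest of $\Sigma$ is mapped into shrinking neighborhoods of $-\xi$. Thus
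\begin{equation}\label{eq:Psi}
  \sup_{x\in\Sigma}\big|\Psi(x)-(x/R-\xi)\big|\to0 .
\end{equation}

Write $\Psi_*\hat\gamma=e^{2v}g_{S^2}$. Since $RH\to2$ uniformly, \eqref{eq:Psi} shows that $e^{2v}\to1$ weakly. Among the M\"obius maps generated by gradients of linear functions, the identity is a non-degenerate zero of the center of mass of the transported round measure. After composing $\Psi$ with M\"obius maps that tend to the identity, we may therefore assume $\int ye^{2v}=0$.

Lemma~\ref{lem:KW} now gives $|\int\Psi\,d\sigma|\le C\|\sigma\|^2$. On the other hand, Step 2 and \eqref{eq:Psi} give $\int\Psi\,d\sigma=(-\xi+o(1))\|\sigma\|$. Since $|\xi|=1$ and $0<\|\sigma\|\to0$, this is a contradiction. \qed

\section{The reduced equation}\label{sec:red}

In the range $\rmin\sim R$ we use a Lyapunov--Schmidt reduction, as Eichmair and Koerber do \cite{EK1,EK2}. They expand the energy. We compute the obstruction from \eqref{eq:hat} instead, which requires only first order information on the surface.

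\subsection{Construction}

Let $\fg$ be a metric which is $C^4$-close to $g^e$ on a fixed closed shell around $S^2$. For small $u\in W^{4,4}(S^2)$ with $\int uy=0$, consider the surface $\Sigma(u)=\{(1+u(y))y\}$ in the metric $\fg$. We look for $u$, $\lambda\in\IR$ and $b\in\IR^3$ with
\begin{equation}\label{eq:LS}
  E=\langle b,y\rangle,\qquad|\Sigma(u)|=4\pi .
\end{equation}
These equations are given by a $C^1$ map with values in $L^4\times\IR$. Its derivative in $(u,\lambda,b)$ at the Euclidean unit sphere is
\[
  (u,\lambda,b)\mapsto\Big(-\tfrac12\Delta(\Delta+2)u+\lambda-\langle b,y\rangle,\ 2\int u\Big),
\]
which is an isomorphism. So \eqref{eq:LS} has a unique small solution, and it is smooth if $\fg$ is.

Let $Z(\fg)$ consist of $(u,\lambda,b)$ together with $\log(H/2)$, $\Ac$ and $\gamma$, the last three taken in $W^{2,4}(S^2)$. The map $Z$ is $C^1$. At most three derivatives of $\fg$ occur in $E$ and in these norms. Hence
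\begin{equation}\label{eq:DZ}
  (\fg,\dot\fg)\mapsto DZ(\fg)\dot\fg\quad\text{extends continuously to }C^4\times C^3 .
\end{equation}

Given $g$, a point $\xi$ in a compact subset of $\{|\xi|<1\}$, and a large $R$, we apply this to $\fg_{ab}(y)=g_{ab}(R(\xi+y))$. We obtain a vector $b(\xi,R)$ and a sphere $\Sigma_{\xi,R}=R(\xi+\Sigma(u))$ of area $4\pi R^2$, both smooth in $(\xi,R)$. The sphere is of Willmore type if and only if $b=0$. Its parameter in \eqref{eq:W} is then $R^{-2}\lambda$.

\begin{lemma}\label{lem:id}
If $R_i^{-1}\Sigma_i\to S_1(\xi)$ along an admissible sequence and $|\xi|<1$, then $\Sigma_i=\Sigma_{\xi_i,R_i}$ for large $i$, where $\xi_i\to\xi$ and $b(\xi_i,R_i)=0$.
\end{lemma}

\begin{proof}
By connectedness, all of $R_i^{-1}\Sigma_i$ converges in $C^3$. By the inverse function theorem there are $\xi_i\to\xi$ such that the graph function $u_i$ over $S_1(\xi_i)$ satisfies $\int u_iy=0$. The rescaled parameter $\lambda$ tends to zero, so \eqref{eq:W} gives $H\to2$ in $W^{2,4}$ and then $u_i\to0$ in $W^{4,4}$. The claim follows from the uniqueness of small solutions of \eqref{eq:LS}.
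\end{proof}

\subsection{The leading term}

\begin{proposition}\label{prop:B}
Consider metrics $g_i$, radii $R_i$ and numbers $t_i\to0$ such that, on $\IR^3\setminus\{0\}$,
\[
  t_i^{-1}\big(g_i(R_i\,\cdot)-g^e\big)\to k\ \text{ in }C^4_{\rm loc},\qquad t_i^{-2}R_i^2\,\Sc(R_i\,\cdot)\to T\ \text{ in }C^1_{\rm loc}.
\]
Regard the solutions of \eqref{eq:LS} belonging to $(\xi,sR_i)$ as functions of $|\xi|<1$ and $s>0$. Then, in $C^1_{\rm loc}$ with respect to $(\xi,s)$,
\[
  u\to0,\qquad t_i^{-1}\big(\lambda,\log(H/2),\Ac\big)\to(\ell,h,a),\qquad\tfrac{4\pi}3t_i^{-2}b\to\CB,
\]
where
\begin{equation}\label{eq:B}
  \CB(\xi,s)=\int_{S^2}y\,\Big(|\nabla h|^2+\tfrac12|a|^2-2\ell h+\tfrac12s^2T\big(s(\xi+y)\big)\Big).
\end{equation}
If $P$ denotes the linearized Ricci tensor of $y\mapsto k(s(\xi+y))$, then
\begin{equation}\label{eq:lin}
  \Delta h+P(y,y)+\ell=0,\qquad\dv a=\nabla h+P(y,\cdot)^T\qquad\text{on }S^2.
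\end{equation}
\end{proposition}

Equations \eqref{eq:lin} determine $\ell$, $\nabla h$ and the trace free tensor $a$. They therefore determine $\CB$.

\begin{proof}
The tensors $t_i^{-1}(\fg-g^e)$ converge in $C^4$, and their derivatives in $(\xi,s)$ converge in $C^3$. By \eqref{eq:DZ}, $t_i^{-1}(Z(\fg)-Z(g^e))$ converges in $C^1_{\rm loc}$. This proves the first two statements.

Let $\hat\gamma=\frac14H^2\gamma$, viewed as a metric on $S^2$ close to the round one in $W^{2,4}$. For the round metric, the conformal Killing operator maps $W^{2,4}$ vector fields onto the trace free symmetric $W^{1,4}$ tensors. Its kernel therefore varies smoothly with the metric. We obtain conformal Killing fields $X_1,X_2,X_3$ which depend smoothly on $\hat\gamma$ and equal $\nabla y_j$ for the round metric. Put $\varphi_j=-\frac12\dv_{\hat\gamma}X_j\in W^{1,4}\subset C^0$. Then $\varphi\to y$ in $C^1_{\rm loc}$ with respect to $(\xi,s)$.

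The divergence theorem gives $\int\varphi\,d\hat\mu=0$. The Kazdan--Warner identity $\int X_j(\hat K)\,d\hat\mu=0$ of \cite{KW} gives $\int\varphi\hat K\,d\hat\mu=0$. Inserting \eqref{eq:hat}, we arrive at the exact formula
\[
  \int\varphi\,\langle b,y\rangle\dmu=\int\varphi\,\big(q+\lambda(1-\tfrac14H^2)\big)\dmu .
\]
Apart from $\Sc$, each term in the last bracket is a product of two of the quantities just expanded. So the right hand side, divided by $t_i^2$, converges to $\CB$ in $C^1_{\rm loc}$. The matrix acting on $b$ converges to $\frac{4\pi}3\mathrm{Id}$ in the same sense. This proves the statement on $b$. In particular $b=o(t_i)$, and \eqref{eq:lin} follows on dividing \eqref{eq:LS} and the Codazzi equation by $t_i$.
\end{proof}

\subsection{The Schwarzschild contribution}

For $|\xi|<1$ let
\[
  \Phi_0(\xi)=4\pi\sum_{l=0}^\infty\frac{(l+2)(l+3)}{(l+1)(2l+3)}|\xi|^{2l+2},\qquad\Phi(\xi)=\Phi_0(\xi)+\frac12\int_{|x-\xi|>1}T\,dx .
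\]
Note that $D^2\Phi_0\ge16\pi$ and that $\Phi_0\to\infty$ as $|\xi|\to1$. Up to a constant factor, $\Phi$ is the reduced energy found in \cite{EK1}. The convexity of its second term was observed in \cite{EK2}.

\begin{lemma}\label{lem:Phi}
Let $k=2r^{-1}g^e$ and $0\le T\le\Lambda r^{-4}$. Then $\ell=2/s$ and $\CB(\xi,1)=-\nabla\Phi(\xi)$. If $\partial_r(r^2T)\le0$, then $D^2\Phi\ge16\pi$, and $\Phi$ has a unique critical point $\xi_*$. It satisfies $\Phi_0(\xi_*)\le2\pi\Lambda$.
\end{lemma}

\begin{proof}
Since $k(s\,\cdot)=k/s$, it suffices to take $s=1$. Then $P=-D^2|\xi+y|^{-1}$. Let $\tau=|\xi|$, which we may assume positive. Put $z=-\langle y,\xi\rangle/\tau$ on $S^2$, and let $L_l=L_l(z)$ be the Legendre polynomials. The expansion $|\xi+y|^{-1}=\sum\tau^l|y|^{-l-1}L_l$ gives
\[
  P(y,y)=-\sum(l+1)(l+2)\tau^lL_l,\qquad P(y,\cdot)^T=\sum(l+2)\tau^l\nabla L_l .
\]
The trace free Hessian $Y_l$ of $L_l$ satisfies $\dv Y_l=-\frac12(l-1)(l+2)\nabla L_l$. So \eqref{eq:lin} is solved by
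\[
  \ell=2,\qquad h=\mathrm{const}-\sum_{l\ge1}\frac{l+2}l\tau^lL_l,\qquad a=-\sum_{l\ge2}\frac2l\tau^lY_l .
\]
In integrals against $z$ only neighboring degrees interact. We have $I_l:=\int zL_lL_{l+1}=\frac{4\pi(l+1)}{(2l+1)(2l+3)}$, and integration by parts yields
\[
  \int z\langle\nabla L_l,\nabla L_{l+1}\rangle=l(l+2)I_l,\qquad\int z\langle Y_l,Y_{l+1}\rangle=\tfrac12(l-1)l(l+2)(l+3)I_l .
\]
Therefore
\begin{align*}
  \int z\big(|\nabla h|^2+\tfrac12|a|^2-4h\big)
  &=8\pi\sum_{l\ge1}\frac{(l+2)(l+3)\big[(l+2)+(l-1)\big]}{(2l+1)(2l+3)}\tau^{2l+1}+16\pi\tau\\
  &=8\pi\sum_{l\ge0}\frac{(l+2)(l+3)}{2l+3}\tau^{2l+1}.
\end{align*}
By axial symmetry, the first three terms of \eqref{eq:B} thus contribute $-\nabla\Phi_0$. The last term is minus the gradient of the volume integral in $\Phi$.

That integral equals $\int_{S^2}\int_{\varrho(\omega,\xi)}^\infty r^2T(r\omega)\,dr\,d\omega$, where $\varrho(\omega,\xi)=\max\{r:|r\omega-\xi|\le1\}$ is concave in $\xi$. If $\partial_r(r^2T)\le0$, the inner integral is convex and non-increasing in $\varrho$, hence convex in $\xi$. So $D^2\Phi\ge16\pi$. Since $\Phi\ge\Phi_0$, there is a unique critical point, and $\Phi_0(\xi_*)\le\Phi(0)\le2\pi\Lambda$.
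\end{proof}

\section{Existence, uniqueness and maximality of the foliation}\label{sec:fol}

\subsection{Filled metrics}

Given $\Lambda$, fix $\tau_0<1$ such that $\Phi_0(\xi)>2\pi\Lambda$ for $|\xi|\ge\tau_0$.

\begin{proposition}\label{prop:main}
There are $\eta_0,\delta>0$, depending only on $\Lambda$, such that the following hold for every filled metric with $m,\eta\le\eta_0$ and every $R\ge1/\eta_0$.
\begin{enumerate}
\item[\rm(i)] Every sphere of Willmore type with area $4\pi R^2$ and $\int H^2\dmu\le24\pi$ has $\rmin\ge\delta R$.
\item[\rm(ii)] Under \eqref{C}, the map $b(\cdot,R)$ has exactly one zero $\xi_R$ in $\{|\xi|\le\tau_0\}$. This zero is interior and non-degenerate. The sphere $\Sigma_R=\Sigma_{\xi_R,R}$ has $H>0$, $m_H\ge m/2$, $m\le R^3\lambda\le3m$ and $d\lambda/dR<0$.
\item[\rm(iii)] Under \eqref{C}, a sphere as in {\rm(i)} which encloses the origin or has $m_H\ge m/2$ equals $\Sigma_R$.
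\item[\rm(iv)] Under \eqref{C} and \eqref{D}, the family $R\mapsto\Sigma_R$ has positive normal speed.
\end{enumerate}
\end{proposition}

\begin{proof}
If (i) failed for all $\eta_0$ and $\delta$, we would get a sequence contradicting Theorem~\ref{thm:pos}.

For the other parts it suffices to take an arbitrary sequence with $m_i,\eta_i,R_i^{-1}\to0$ and to verify them along a subsequence. Let $t_i=m_i/R_i$. By \eqref{A}, \eqref{B} and the Arzel\`a--Ascoli theorem, Proposition~\ref{prop:B} applies with $k=2r^{-1}g^e$ and $0\le T\le\Lambda r^{-4}$. Condition \eqref{C} gives $\partial_r(r^2T)\le0$.

(ii) The maps $-\frac{4\pi}3t_i^{-2}b(\cdot,R_i)$ converge to $\nabla\Phi$ in $C^1(\{|\xi|\le\tau_0\})$, and $|\xi_*|<\tau_0$. So they have a zero near $\xi_*$. Their differentials are uniformly positive definite, so the zero is unique and non-degenerate, and $R\,\partial_R\xi_R$ is bounded. The parameter in \eqref{eq:W} belonging to $(\xi,sR_i)$ is $m_iR_i^{-3}(2s^{-3}+o(1))$ in the $C^1$ sense. This gives the claims on $\lambda$. Clearly $H>0$, and by \eqref{eq:mH} and \eqref{eq:lin},
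\[
  \frac{m_H(\Sigma_R)}m\to-\frac1{8\pi}\int_{S^2}P(y,y)=\frac\ell2=1 .
\]

(iii) Let $\Sigma_i$ be such spheres. In both cases Lemma~\ref{lem:int} gives $\rho\le CR$, so the sequence is admissible. By (i), $R^{-1}\Sigma$ converges in $C^3$ to $S_1(\xi)$ with $|\xi|\ne1$. Suppose that $|\xi|>1$. Then $\Sigma$ does not enclose the origin. Moreover $P=-D^2|\xi+y|^{-1}$ is trace free and divergence free in the unit ball, so $\int_{S^2}P(y,y)=0$. Then \eqref{eq:mH} gives $\limsup m_H/m\le0$, and neither hypothesis holds. Hence $|\xi|<1$. By Lemma~\ref{lem:id}, $\Sigma_i=\Sigma_{\xi_i,R_i}$ with $b(\xi_i,R_i)=0$. In the limit $\xi=\xi_*$, so $|\xi_i|<\tau_0$ and $\xi_i=\xi_{R_i}$.

(iv) Now $T$ is even, so $\CB(0,s)=0$ for all $s$. It follows that $\xi_R\to0$ and $R\,\partial_R\xi_R\to0$. Since $u\to0$ in $C^1$ with respect to $(\xi,s)$, the $R$-derivative of $R(\xi_R+(1+u)y)$ tends uniformly to $y$. So does the normal.
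\end{proof}

\subsection{Existence and uniqueness}

Decrease $\eta_0$ so that $\delta/\eta_0>1$ and so that Lemmas~\ref{lem:fill}, \ref{lem:int} and \ref{lem:genus} apply. Given $(M,g)$, rescale until $m\le\eta_0$, pass to a filled metric, and set $R_0=1/\eta_0$.

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
The spheres $\Sigma_R$ satisfy $\rmin\ge\delta R>1$, so they lie in the original manifold. They depend smoothly on $R$ because $\xi_R$ is non-degenerate. Under \eqref{D} they move strictly outward and leave every compact set. They therefore foliate the exterior of $\Sigma_{R_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:un}]
By Lemma~\ref{lem:genus}, $\Sigma$ is a sphere in either case. Choose $C\ge1$ with $\diam\Sigma\le CR$. If $\rmin>CR$, then $\Sigma$ does not enclose the origin and there is nothing to prove. Otherwise, for $r_0$ large, we have $R\ge R_0$. Also $\int H^2\dmu\le24\pi$ for $r_0$ large, by Remark~\ref{rem:adm} and Proposition~\ref{prop:curv}. Now apply parts (i) and (iii) of Proposition~\ref{prop:main}.
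\end{proof}

\subsection{Maximality}

Proposition~\ref{prop:main}(iii) holds on all of $\IR^3$, so we can maximize $m_H$ there without an obstacle. By a \emph{weak immersion} we mean a map in $W^{2,2}\cap W^{1,\infty}(S^2,\IR^3)$ whose induced metric is uniformly positive. We use two known results.
\begin{itemize}
\item A sphere in $\IR^3$ of area $4\pi$ with $\|\Ac^e\|_{L^2}$ small has, after translation, a conformal parametrization which is close to the identity in $W^{2,2}$ and whose conformal factor is uniformly close to $1$ (De Lellis and M\"uller \cite{DM1,DM2}).
\item A weak immersion into a smooth Riemannian manifold which is critical for $\int H^2\dmu$ under an area constraint becomes a smooth immersion after conformal reparametrization (Mondino and Rivi\`ere \cite{MR}).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Fix $R\ge R_0$. Let $\beta$ be the infimum of $\int H^2\dmu$ over smooth immersed spheres of area $4\pi R^2$ in the filled metric. The infimum over weak immersions is the same. Indeed, the differential of a weak immersion has vanishing mean oscillation. Its mollifications are thus immersions with uniform bounds, and they converge in $W^{2,2}$. Their area can be corrected by a dilation.

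By comparison with $\Sigma_R$, there is a minimizing sequence with $m_H\ge m/2$. By Lemma~\ref{lem:int} it stays in a fixed ball and satisfies $\int(H^e)^2\dmu^e\le16\pi+Cm$. For $\eta_0$ small, its members are therefore embedded and have $\|\Ac^e\|_{L^2}$ small. The parametrizations of De Lellis and M\"uller subconverge, weakly in $W^{2,2}$, to a weak immersion. Their differentials converge boundedly almost everywhere, so the area converges. As $H$ is affine in the second derivatives, $\int H^2\dmu$ is lower semicontinuous.

The limit thus attains $\beta$. It is smooth by \cite{MR}, embedded by the Li--Yau inequality, and of Willmore type with $m_H\ge m/2$. By Proposition~\ref{prop:main}(iii) it equals $\Sigma_R$, and so does every other minimizer. Finally, a surface which is not a sphere has $m_H<0$ by Lemma~\ref{lem:genus}. This proves the theorem, with $r_0=1$ in the present units.
\end{proof}

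\begin{proof}[Proof of Corollary~\ref{cor}]
(i) By Lemma~\ref{lem:genus} and Theorem~\ref{thm:un}, the surface is a sphere with $\rmin\ge\delta R$. We now use \cite[Theorem 1]{EKMS}, which collects results of \cite{EK1,EK2}.\footnote{In \cite{EK1} the range $\rmin\gg R$ is treated assuming decay of five derivatives of $g$. We quote the result as it is stated in \cite{EKMS}, and use it nowhere else.} It says that, under the present hypotheses, every sphere of Willmore type with $m_H\ge0$, $\rmin\ge\delta R$ and $R$ large belongs to the family constructed in \cite{EK2}. The members of that family enclose the origin, so Theorem~\ref{thm:un} identifies the surface with $\Sigma_R$.

(ii) Centered spheres are of Willmore type and have $m_H=m$, so they are the $\Sigma_R$. By scaling, $r_0$ and $R_0$ are universal multiples of $m$. A surface in $\{r>r_0\}$ with $m_H\ge m$ is a sphere, and $R\ge\rmin/C$ by \eqref{eq:cmp}. So $R\ge R_0$ if $\rmin/m$ is large, and Theorem~\ref{thm:max} applies.
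\end{proof}

\section{An end without a foliation}\label{sec:exa}

We prove Theorem~\ref{thm:sharp}. A foliation means here a continuous nested family of spheres which sweeps out a neighborhood of infinity.

\subsection{The metric}

Choose $\zeta\in C^\infty_c(B_1(0))$ with $\zeta=x_1x_2x_3-\frac13x_3^3$ near $0$. Let $k^0$ be the symmetric tensor whose only non-zero entries are $k^0_{12}=k^0_{21}=\partial_3\zeta$ and $k^0_{13}=k^0_{31}=-\partial_2\zeta$. Its trace and double divergence vanish, and hence so does its linearized scalar curvature. Its linearized Ricci tensor $P^0$ is therefore divergence free. A direct computation gives the invertible matrix
\[
  P^0(0)=\begin{pmatrix}0&1&0\\1&1&0\\0&0&-1\end{pmatrix}.
\]

Fix a unit vector $p$, and let $\varepsilon\in(0,\frac1{10})$ be chosen below. With $r_n=n!$, put
\[
  k^\varepsilon(x)=k^0\Big(\frac{x-p}\varepsilon\Big),\qquad g_0=g^e+\sum_nr_n^{-1}k^\varepsilon(x/r_n).
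\]
This is a metric outside a large ball, and $\Sc(g_0)=O(r^{-4})$ with corresponding bounds for all derivatives. So the operator $8\Delta_{g_0}-\Sc(g_0)$ maps $1+\frac1{2r}$ to a function of order $r^{-4}$.

The kernel $-\frac1{4\pi}(|x-x'|^{-1}-|x|^{-1})$ defines a right inverse of $\Delta^e$ on exterior domains. It maps the H\"older space with decay $r^{-7/2}$ to the $C^{2,\alpha}$ space with decay $r^{-3/2}$, with a scale invariant bound. On the complement of a sufficiently large ball, the contraction principle and Schauder estimates thus give a solution of
\[
  8\Delta_{g_0}U=\Sc(g_0)U,\qquad\partial^j\Big(U-1-\frac1{2r}\Big)=O(r^{-3/2-j}).
\]
The metric $g=U^4g_0$ is scalar flat and has the required decay. Evaluating the mass integral on spheres where $g_0=g^e$ shows that its ADM mass is $1$. Proposition~\ref{prop:B} applies to $g$ with radii $r_n$ and $t_n=1/r_n$, and with
\[
  k=2r^{-1}g^e+k^\varepsilon,\qquad T=0 .
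\]

\subsection{Limits of leaves}

Suppose that $g$ admits a foliation as in Theorem~\ref{thm:sharp}. By Remark~\ref{rem:adm}, every divergent sequence of leaves is admissible. For $\theta=2$ or $\theta=10$ we have $g_0=g^e$ on $\{\theta\rmin\le r\le2\theta\rmin\}$. So Theorem~\ref{thm:pos} applies, and $\rmin$, $R$ and $\max r$ are comparable on the leaves. By Lemma~\ref{lem:id}, leaves with $R$ comparable to $r_n$ subconverge, after division by $r_n$, to a sphere $s\,S_1(\xi)$ with $|\xi|<1$ and $\CB(\xi,s)=0$.

First take leaves with $\max r=(1-2\varepsilon)r_n$, and leaves with $\rmin=(1+2\varepsilon)r_n$. Their limits avoid the support of $k^\varepsilon$. For them $\CB(\xi,s)=-s^{-2}\nabla\Phi_0(\xi)$, so $\xi=0$. These limits are thus the spheres $\{r=1\mp2\varepsilon\}$. The leaves through $r_np$ lie in between. Their limit is a sphere $s\,S_1(\xi)$ through $p$ with
\begin{equation}\label{eq:bal}
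  |\xi|+|s-1|\le C\varepsilon,\qquad\CB(\xi,s)=0,
\end{equation}
where $C$ is universal.

It remains to show that \eqref{eq:bal} is impossible for small $\varepsilon$. Suppose that it holds along a sequence $\varepsilon\to0$. In \eqref{eq:lin}, $P$ is the sum of the Schwarzschild term and
\[
  P^\varepsilon(y)=\frac{s^2}{\varepsilon^2}\,P^0\Big(\frac{s(\xi+y)-p}\varepsilon\Big).
\]
The contribution of the Schwarzschild term to $(\ell,\nabla h,a)$ tends to $(2,0,0)$, because $\xi\to0$. The vector valued function $P^\varepsilon(y,\cdot)$ is bounded in $L^1(S^2)$ and supported within distance $C\varepsilon$ of $p$. Its integral vanishes by the divergence theorem, so it tends weakly to zero as a measure. The solution operators for \eqref{eq:lin} have kernels which are smooth off the diagonal. We conclude that $\ell\to2$, that $\int yh\to0$, and that $\nabla h$ and $a$ tend to zero locally uniformly on $S^2\setminus\{p\}$.

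On the other hand, $\int|\nabla h|^2+\frac12|a|^2$ is bounded away from zero. If it were not, we could dilate \eqref{eq:lin} by $s/\varepsilon$ about the point $p/s-\xi\in S^2$ and pass to the limit in the sense of distributions. This would give $P^0(p,\cdot)=0$ on the plane $p^\perp$, although $P^0(0)$ is invertible.

It follows from \eqref{eq:B} that $\liminf\langle\CB(\xi,s),p\rangle>0$, contradicting \eqref{eq:bal}. So for small $\varepsilon$ the metric $g$ has no such foliation. \qed

\end{document}
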